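\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=cyan]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
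\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Sh}{\mathrm{Sh}_{\mathbb{K},\Sigma}}
\newcommand{\Vcan}{\widetilde{V}^{\mathrm{can}}}

\begin{document}

\title[Coherent cohomology and Hecke summation]{Coherent cohomology of Shimura varieties and Hecke summation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Su, the cohomology of the canonical extension of an automorphic vector bundle is the relative Lie algebra cohomology of the space of all automorphic forms. We prove that it is already computed by an explicit finite-dimensional subcomplex, spanned by Hecke eigenforms with an infinitesimal character. For an irreducible bundle this subcomplex consists of values of Eisenstein series attached to square-integrable harmonic forms on Levi subgroups, and we show that these series have no pole at the point of evaluation. The results hold in all degrees and for all weights, regular or not.

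\medskip\noindent\textsc{R\'esum\'e.}
Nous montrons que la cohomologie de l'extension canonique d'un fibr\'e automorphe se calcule par un complexe explicite de dimension finie, engendr\'e par des formes propres. Pour un fibr\'e irr\'eductible, de poids quelconque, ce complexe s'obtient par sommation de Hecke \`a partir de formes harmoniques de carr\'e int\'egrable sur les sous-groupes de Levi.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Automorphic representations of irregular weight, starting with modular forms of weight one, enter algebraic geometry through coherent cohomology. Let $(G,X)$ be a Shimura datum and $\Sh$ an admissible toroidal compactification of the associated complex Shimura variety at a neat level $\K$. A representation $V$ of the Hodge parabolic $P_h\subseteq G_\C$ defines an automorphic vector bundle, which has a canonical extension $\Vcan$ to $\Sh$. Building on Franke's solution \cite{Franke} of Borel's conjecture, Su \cite[Theorem 5.7]{Su} constructed Hecke-equivariant isomorphisms
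\begin{equation}\label{Su}
H^i(\Sh,\Vcan)\cong H^i_{(\fp,K)}(\cA^\K\otimes V).
\end{equation}
Here $\cA$ is the space of automorphic forms on $G$ and, up to the split center, $\fp$ is the Lie algebra of $P_h$ and $K$ is the stabilizer of $h\in X$.

When the Shimura variety is compact, Hodge theory says much more: the cohomology is a finite-dimensional space of harmonic forms, with a basis of eigenforms. In the non-compact case the complex on the right of (\ref{Su}) involves derivatives of all orders of Eisenstein series and of their residues. It is in general infinite-dimensional even after the generalized infinitesimal character has been fixed, and neither the center $\fZ(\fg)$ of the enveloping algebra nor the Hecke algebra acts on it semisimply. Thus (\ref{Su}) only represents an eigenclass by a form killed by an unspecified power of the corresponding maximal ideal.

The modular curve shows what to hope for. Hecke \cite{Hecke} proved that for $k\geq1$ the series
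\[\sum_{(c,d)\equiv(c_0,d_0)\bmod N}(cz+d)^{-k}\,y^s|cz+d|^{-2s}\]
continue holomorphically to $s=0$. Their values, together with the square-integrable harmonic forms, span a finite-dimensional subcomplex of the Dolbeault complex, and this subcomplex computes the coherent cohomology in weight $k$. Its differential vanishes unless $k=2$, when $\overline\partial$ sends Hecke's non-holomorphic series to an invariant form.

We prove that the same procedure works for every Shimura variety. For $V$ irreducible and $P$ a standard parabolic subgroup of $G$, we introduce in Definition \ref{data} a space $\cH^i_{P,\lambda}$ of $(0,i)$-forms, induced from square-integrable harmonic forms on the Levi subgroup of $P$ with exponent $\lambda$. For $P=G$ it is the usual space of $L^2$ harmonic forms, and for the modular curve the exponent along the Borel subgroup is dominant exactly when $k\geq1$. Our result is the following (see Theorems \ref{Hecke} and \ref{main}).

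\begin{Thm*}
Let $V$ be any finite-dimensional algebraic representation of $P_h$. The complex $C^*_{(\fp,K)}(\cA\otimes V)$ has an explicit $G(\A_f)$-stable subcomplex $\cE^*(V)$ with the following properties.

$(i)$ $\cE^*(V)^\K$ is finite-dimensional and has a basis of simultaneous eigenvectors for $\fZ(\fg)$ and the Bernstein centers of all the groups $G(\Q_p)$. There are Hecke-equivariant isomorphisms
\[H^i(\Sh,\Vcan)\cong H^i(\cE^*(V)^\K).\]

$(ii)$ Suppose $V$ is irreducible. If $\lambda$ is dominant, the Eisenstein series $E(\omega_s)$ of every $\omega\in\cH^i_{P,\lambda}$ is holomorphic at $s=0$. Evaluation at $s=0$ is a $G(\A_f)$-equivariant isomorphism
\begin{equation}\label{model}
\Big(\bigoplus_{P,\ \lambda\ \mathrm{dominant}}\cH^i_{P,\lambda}\Big)\Big/(\text{functional equations})\xrightarrow{\ \sim\ }\cE^i(V),
\end{equation}
and the differential strictly decreases $|\lambda|$.

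$(iii)$ Suppose $V$ is irreducible. Then $\overline\partial^*$ vanishes on $\cE^*(V)$. Hence every cohomology class is represented by a closed and coclosed automorphic form with an infinitesimal character, and every Hecke eigenclass by such a form which is a Hecke eigenform.
\end{Thm*}

Parts of $(ii)$ have a long history. In degree $0$, Harris \cite{Harris84} studied holomorphic Eisenstein series on Shimura varieties in the range of absolute convergence. Outside that range, Hecke summation was analyzed by Shimura \cite{Shimura} for series of Siegel type on symplectic and unitary groups, and by Weissauer \cite{Weissauer} for Siegel and Klingen series on the Siegel modular group. Horinaga \cite{Horinaga} expressed nearly holomorphic Hilbert--Siegel forms through cusp forms and leading terms of Eisenstein series when the infinitesimal character is sufficiently regular. In higher degree, Harris \cite{Harris90} treated cuspidal and square-integrable harmonic forms, and Harris and Zucker \cite{HZ1}, \cite{HZ3} lifted cuspidal boundary classes by absolutely convergent Eisenstein series. The idea of summing harmonic forms on the boundary comes from Harder's work \cite{Harder} on local systems; see also \cite{Schwermer}.

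The closest general statement is obtained by applying Franke's filtration of $\cA$ to (\ref{Su}), as \cite[Theorem 19]{Franke} does for local systems. This gives a spectral sequence whose first page is the left hand side of (\ref{model}). It only describes graded pieces, which are lifted to $\cA$ by taking Laurent coefficients of Eisenstein series with possibly complicated poles, and such lifts need not be eigenforms. Our theorem says that on harmonic forms the poles are absent, so that the first page is realized as a subcomplex. We use (\ref{Su}) and Franke's filtration as inputs and do not reprove them.

The proof rests on comparing two vectors attached to each piece of the constant term of an automorphic $(0,i)$-form: its exponent $\nu$, and a weight $\mu$ which records the exponent that a form constant in the directions normal to the boundary would have. We call a form tame if $\re\nu\leq\mu$ throughout. There are three steps. First, the positivity of a Laplacian on the Levi subgroup gives $|\mu|\leq|\re\nu|$ for square-integrable pieces, and we turn this inequality into a maximum principle. It shows that all Laurent coefficients of our Eisenstein series are tame. Second, we deduce that a nonzero $L^2$ harmonic form is never $\overline\partial^*$ of a tame form. A pole of $E(\omega_s)$ at $s=0$ would produce such a form on some Levi subgroup, so there is no pole. Third, we characterize the values of the Eisenstein series by boundary conditions, analogous to the absolute boundary conditions of Hodge theory. These conditions are preserved by the action of the unipotent radical of $P_h$, which allows us to treat representations $V$ that are not semisimple. No information about $L$-functions or the classification of the residual spectrum is needed.

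The paper is organized as follows. Section \ref{s1} defines the weights and computes $\overline\partial$ and $\overline\partial^*$ on constant terms. Section \ref{s2} contains the maximum principle and its consequence for $L^2$ harmonic forms. Section \ref{s3} proves the holomorphy of the Eisenstein series. Section \ref{s4} deduces the main theorem and shows by examples that neither the dominance condition nor the differential can be dispensed with.

\section*{Notations and conventions}

As in \cite{Su}, $G$ is connected and its maximal $\Q$-split central torus $A_G$ is also its maximal $\R$-split central torus. We write $\fg$ for the complexified Lie algebra of the intersection of the kernels of the rational characters of $G$. A point $h\in X$ gives $\fg=\fk\oplus\fp_+\oplus\fp_-$. We put $\fp=\fk\oplus\fp_-$ and let $K$ be the maximal compact subgroup of the stabilizer of $h$. In \cite{Su} the objects $\fg,\fp,K$ are called $\mathfrak m_G,\fp_o,K_o$. The action of $G(\A_f)$ in (\ref{Su}) is right translation, twisted by a character on each $A_G$-isotypic summand of $V$; we suppress the twist.

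Fix a minimal rational parabolic $P_0$ and a maximal $\Q$-split torus in it, and choose $h$ so that its Cartan involution preserves this torus. All parabolic subgroups $Q=L_QN_Q$ are standard. Let $\fa_Q\subseteq\fg_\R$ be the real Lie algebra of the $\Q$-split center of $L_Q$, intersected with $\fg_\R$; thus $\fa_G=0$. We identify $\fa_Q$ with its dual by means of $\ip{\cdot}{\cdot}=2B$, where $B$ is the Killing form, and extend $\ip{\cdot}{\cdot}$ bilinearly. For $R\subseteq Q$ there is an orthogonal decomposition $\fa_R=\fa_Q\oplus\fa_R^Q$. The projection of $\nu$ to $\fa_{Q,\C}$ is $\nu_Q$, and $\Delta_R^Q\subseteq\fa_R^Q$ is the set of simple roots of $R\cap L_Q$. We omit the superscript $G$ and abbreviate the subscript $P_0$ to $0$. A vector $\nu\in\fa_{R,\C}$ is \emph{$Q$-dominant} if $\ip{\re\nu}{\alpha}\geq0$ for all $\alpha\in\Delta_R^Q$, and \emph{dominant} if this holds with $Q=G$. The half sum of the positive roots is $\rho$. For a dominant $\lambda\in\fa_0$, $P_\lambda$ is the parabolic whose Levi subgroup is the centralizer of $\lambda$, and $W_\lambda(P,Q)$ is the set of elements of the rational Weyl group $W$ which fix $\lambda$ and map $\Delta_0^P$ onto $\Delta_0^Q$.

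Let $\cA_Q$ be the space of automorphic forms on $A_G(\R)^\circ N_Q(\A)L_Q(\Q)\backslash G(\A)$ \cite[I.2.17]{MW}, and $\cA=\cA_G$. The constant term of $f$ along $R$ is $f_R$, and $\log_Q:G(\A)\to\fa_Q$ is the usual map given by an Iwasawa decomposition. For $H\in\fa_Q$ put
\[\partial_Hf(g)=\tfrac{d}{dt}\big|_{t=0}\,e^{-t\rho(H)}f(\exp(tH)g).\]
Then $\cA_Q$ is the direct sum of the generalized eigenspaces $\cA_{Q,\nu}$ of these operators. We write $f_{R,\nu}$ for the component of $f_R$ in $\cA_{R,\nu}$, and call $\nu$ an \emph{exponent} of $f$ along $R$ if $f_{R,\nu}\neq0$. Forms with a given generalized infinitesimal character have only finitely many exponents altogether.

Every $f\in\cA_{Q,\nu}$ is a finite sum $\sum p_i(\log_Q)e^{\ip{\nu}{\log_Q}}f_i$, with linearly independent polynomials $p_i$ and with $\partial_Hf_i=0$ for all $H$. We call $f$ \emph{square-integrable} if all right translates of the $f_i$ are square-integrable on $L_Q(\Q)\backslash L_Q(\A)^1$. Such $f$ form a submodule $\cA^2_{Q,\nu}$, and we use the same word for sums of them. \emph{Langlands' criterion} \cite[I.4.11]{MW} says that $f\in\cA_{Q,\nu}$ is square-integrable if and only if, whenever $\Delta_R^Q=\{\alpha\}$ has one element, all exponents of $f$ along $R$ are of the form $\nu+c\alpha$ with $\re c<0$. In that case, for any $R\subseteq Q$ and any exponent $\nu'$ along $R$, the vector $\re(\nu'-\nu)$ is a combination of the elements of $\Delta_R^Q$ with strictly negative coefficients.

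\section{The Dolbeault complex along the boundary}\label{s1}

In this section we split the operators $\overline\partial$ and $\overline\partial^*$, acting on constant terms, into a tangential and a normal part. Splittings of this kind go back to \cite{Harder} and \cite{Zucker} for the de Rham complex and to \cite{HZ1} for the Dolbeault complex. Until \S\ref{general}, $V$ is irreducible, so that $\fp_-$ acts trivially on it.

\subsection{Cochains}\label{cochains}

Give $V$ a $K$-invariant Hermitian metric and $\fp_-$ the metric $B(Y,\overline{Y'})$. Put $\V=\bigwedge^*\fp_-^*\otimes V$. The complex computing $H^*_{(\fp,K)}(M\otimes V)$ for a $(\fg,K)$-module $M$ is
\[C(M)=(M\otimes\V)^K,\]
which is exact in $M$. Its differential $d$ corresponds to $\overline\partial$. Let $\delta$ be the formal adjoint of $d$ and $\Box=d\delta+\delta d$. By the formula of Okamoto and Ozeki (\cite{OO}, \cite[\S4.1]{Su}), $\Box$ is induced by an element of $\fZ(\fg)$. By \cite{CO}, $\fZ(\fg)$ acts on the cohomology of $C(M)$ through a character $\chi_V$ depending only on $V$, which vanishes on that element.

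A cochain is \emph{null} if it is killed by a power of $\Box$. If $\fZ(\fg)$ acts locally finitely on $M$, the null cochains form a direct summand $C_0(M)$ of $C(M)$. The complement is acyclic, because $\Box$ is invertible on it and homotopic to zero.

Elements of $C(\cA_Q)$ are called \emph{$Q$-cochains}, or simply cochains if $Q=G$. Since $G(\R)=Q(\R)K$, a $Q$-cochain is determined by its restriction to $Q(\R)\times G(\A_f)$, a $\V$-valued function equivariant under $K_Q=K\cap Q(\R)=K\cap L_Q(\R)$. An endomorphism of $\V$ commuting with $K_Q$ acts on $Q$-cochains by acting on the values of this restriction, and in the same way on $R$-cochains for $R\subseteq Q$. This action commutes with left translation by $Q(\A)$. Hence it commutes with the operators $\partial_H$, and with the constant terms, Eisenstein series and intertwining operators formed inside $L_Q$. It also commutes with $\fZ(\fg)$, which acts on $\cA_Q$ through the center of the enveloping algebra of $L_Q$.

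\subsection{Weights}\label{weights}

Choose an Iwasawa decomposition $\fg_\R=\fk_\R\oplus\fa\oplus\fn$ with $\fa\supseteq\fa_0$ and $\fn\supseteq\fn_0$, and put $\fb=\fa\oplus\fn$. Through $\fb\cong\fg_\R/\fk_\R$ the algebra $\fb$ acquires a complex structure $j$, and
\[\fb^-:=\fb_\C\cap\fp=\{\widetilde Y:=Y+ijY:Y\in\fb\}\]
is a subalgebra of $\fp$ complementary to $\fk$. We identify it with $\fp_-$ as a Hermitian vector space.

The structure of $(\fb,j)$ is classical \cite[Chapter 2]{PS}. There are dual bases $(\epsilon_k)$ of $\fa^*$ and $(H_k)$ of $\fa$ such that the roots in $\fn$ are among $2\epsilon_k$, $\epsilon_k$ and $\epsilon_k\pm\epsilon_l$ ($k<l$), the subalgebras $\R H_k+\fg_{2\epsilon_k}+\fg_{-2\epsilon_k}$ are commuting copies of $\mathfrak{sl}_2(\R)$, and
\begin{equation}\label{j}
jH_k\in\fg_{2\epsilon_k},\qquad j\fg_{\epsilon_k-\epsilon_l}=\fg_{\epsilon_k+\epsilon_l},\qquad j\fg_{\epsilon_k}=\fg_{\epsilon_k}.
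\end{equation}
So $\fb^-$ is the orthogonal sum of the span of the $\widetilde H$ ($H\in\fa$) and of the spaces $\fb^-_\beta$ spanned by the $\widetilde Y$ ($Y\in\fg_\beta$), where $\beta$ runs through the roots $\epsilon_k$ and $\epsilon_k-\epsilon_l$.

For $H\in\fa$ we define three operators on $\V=\bigwedge^*(\fb^-)^*\otimes V$: the contraction $\iota_H$ with $\widetilde H$, its adjoint $e_H$, and
\[m_H=-\widetilde H-\rho(H),\]
where $\widetilde H$ acts by the coadjoint action on $(\fb^-)^*$ and by the given action on $V$. We have $e_H\iota_{H'}+\iota_{H'}e_H=\ip{H}{H'}$. We extend $\iota_H$ and $e_H$ complex linearly in $H$.

\begin{Lem}\label{m}
$(i)$ The $\widetilde H$ commute with each other, and $\widetilde H$ acts on $\fb^-_\beta$ as the scalar $\beta(H)$.

$(ii)$ The $m_H$ are self-adjoint, and commute with each other and with all $\iota_{H'}$ and $e_{H'}$.

$(iii)$ If $H\in\fa_Q$, then $jH\in\fn_Q$, and $\iota_H,e_H,m_H$ commute with $K_Q$.
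\end{Lem}

\begin{proof}
The sum $\mathfrak u$ of the $\fg_{\epsilon_k+\epsilon_l}$ ($k\leq l$) is an ideal of $\fb$ with $\mathfrak u\cap j\mathfrak u=0$. Therefore $\fb^-\to(\fb/\mathfrak u)_\C$ is an injective homomorphism. It sends $\widetilde H$ to $H$ and $\fb_\beta^-$ into the root space of $\beta$, which proves $(i)$. The $\fk$-component of $\widetilde H$ lies in $i\fk_\R$, so $\widetilde H$ is self-adjoint on $V$. Together with $(i)$ this gives $(ii)$.

Let $H=\sum\epsilon_k(H)H_k\in\fa_Q$. If $\epsilon_k(H)\neq0$ then $\fg_{2\epsilon_k}\subseteq\fn_Q$, so $jH\in\fn_Q$. Now $K_Q$ fixes $H$, normalizes $\fn_Q$ and preserves the complex structure on $\fg_\R/\fk_\R$, into which $\fn_Q$ injects. Hence $K_Q$ fixes $\widetilde H$. The actions of $K_Q$ on $\fp_-$ and of $\widetilde H$ on $\fb^-$ both come from the adjoint action on $(\fp\cap\mathfrak q)/(\fk\cap\mathfrak q)$, where $\mathfrak q=\mathrm{Lie}(Q)_\C$, so they commute.
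\end{proof}

A $Q$-cochain has \emph{weight} $\mu\in\fa_Q$ if $m_H$ acts on it as $\ip{\mu}{H}$ for all $H\in\fa_Q$. It has \emph{type} $(\nu,\mu)$ if moreover it lies in $C(\cA_{Q,\nu})$. Every constant term is a finite sum
\[\phi_Q=\sum_{\nu,\mu}\phi_{Q,\nu,\mu}\]
of \emph{components} of type $(\nu,\mu)$. For $R\subseteq Q$, the constant term of $\phi_{Q,\nu,\mu}$ along $R$ is the sum of the $\phi_{R,\nu',\mu'}$ with $\nu'_Q=\nu$ and $\mu'_Q=\mu$.

\begin{Prop}\label{split}
Let $H$ run through an orthonormal basis of $\fa_Q$. On $Q$-cochains we have
\begin{equation}\label{dd}
d=d^Q+\sum_He_H(\partial_H-m_H),\qquad\delta=\delta^Q-\sum_H\iota_H(\partial_H+m_H),
\end{equation}
where $d^Q$ and $\delta^Q$ are formally adjoint invariant differential operators along $L_Q(\R)\cap L_Q(\A)^1$. They commute with $\partial_H,m_H$ and anticommute with $e_H,\iota_H$ for all $H\in\fa_Q$. Consequently, with $\Box^Q=d^Q\delta^Q+\delta^Qd^Q$,
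\begin{gather}
\Box=\Box^Q+\sum_H(m_H^2-\partial_H^2),\label{box}\\
d\iota_H+\iota_Hd=\partial_H-m_H,\qquad\delta e_H+e_H\delta=-(\partial_H+m_H).\label{Cartan}
\end{gather}
\end{Prop}

\begin{proof}
The orthogonal complement $\mathfrak c$ of $\{\widetilde H:H\in\fa_Q\}$ in $\fb^-$ is an ideal. Restricting relative cochains from $\fp$ to $\fb^-$ turns $d$ into the Chevalley--Eilenberg differential of $\fb^-$. Writing $D_Y$ for right differentiation, we get
\[d=d_{\mathfrak c}+\sum_He_H(D_{\widetilde H}-\rho(H)-m_H),\qquad d_{\mathfrak c}=\sum_Ye(Y)D_Y+d_{\mathrm{alg}}.\]
Here $Y$ runs through an orthonormal basis of $\mathfrak c$ adapted to the above decomposition of $\fb^-$, $e(Y)$ is exterior multiplication by the dual vector, and $d_{\mathrm{alg}}\in\mathrm{End}(\V)$ is the differential of $\mathfrak c$ with coefficients in $V$. The group $\exp\fb$ acts simply transitively on each component of $X$, and the invariant measure is its left Haar measure. For this measure the adjoint of $D_Y$ is $-D_{\overline Y}+\mathrm{tr}(\mathrm{ad}_\fb\overline Y)$. Hence
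\[\delta=d_{\mathfrak c}^*+\sum_H\iota_H(-D_{H-ijH}+\rho(H)-m_H).\]

Now evaluate on $Q(\R)\times G(\A_f)$, where right differentiation by $\fn_Q$ kills $Q$-cochains. By Lemma \ref{m} $(iii)$, both $D_{H\pm ijH}$ become $\partial_H+\rho(H)$. This gives (\ref{dd}), with $d^Q,\delta^Q$ induced by $d_{\mathfrak c},d_{\mathfrak c}^*$. These operators commute with left translation by $L_Q(\R)$ because the other terms of (\ref{dd}) do. In them each $Y$ may be replaced by its projection to the Lie algebra of $L_Q$, which is tangent to $L_Q(\A)^1$. They remain formally adjoint on that group, since it acts on $\fn_Q$ with determinant $\pm1$.

If $Y\in\fb^-_\beta$ and $\beta$ is nonzero on $\fa_Q$, then $Y,\overline Y\in\fn_{Q,\C}$ by (\ref{j}), and the corresponding terms disappear. By Lemma \ref{m}, the remaining $e(Y)$, the operator $d_{\mathrm{alg}}$ and their adjoints commute with $m_H$. They anticommute with $e_H$ and $\iota_H$ because $\widetilde H\perp\mathfrak c$. The last two formulas follow from (\ref{dd}) and these relations.
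\end{proof}

\begin{Cor}\label{pos}
On square-integrable $Q$-cochains, $\Box^Q$ is diagonalizable with real eigenvalues $\geq0$, and its kernel is killed by $d^Q$ and $\delta^Q$. If $\phi\neq0$ is a square-integrable null $Q$-cochain of type $(\nu,\mu)$, then
\begin{equation}\label{ineq}
\ip{\re\nu-\mu}{\re\nu}\geq0,
\end{equation}
and equality implies $\nu=\mu$ and $d^Q\phi=\delta^Q\phi=0$.
\end{Cor}

\begin{proof}
Square-integrable automorphic forms are smooth vectors of a unitary representation, so $d^Q$ and $\delta^Q$ are adjoint on them. As $\Box^Q$ is locally finite by (\ref{box}), the first assertion follows. By (\ref{box}) the eigenvalue of $\Box^Q$ on $\phi$ is $\ip{\nu}{\nu}-|\mu|^2$. Thus $|\re\nu|^2-|\mu|^2\geq|\operatorname{Im}\nu|^2$, and
\[2\ip{\re\nu-\mu}{\re\nu}=|\re\nu|^2-|\mu|^2+|\re\nu-\mu|^2\geq|\operatorname{Im}\nu|^2+|\re\nu-\mu|^2.\qedhere\]
\end{proof}

\subsection{Boundary conditions and harmonic data}

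\begin{Def}\label{bc}
A cochain $\phi$ is \emph{tame} if
\[\phi_{Q,\nu,\mu}\neq0\ \Longrightarrow\ \ip{\re\nu-\mu}{H}\leq0\text{ for all dominant }H\in\fa_Q.\]
A component $\phi_{Q,\nu,\mu}$ is \emph{critical} if $\re\nu=\mu$. We say that $\phi$ is \emph{horizontal} if it is tame and each critical component $\phi_{Q,\nu,\mu}$ is killed by all $\iota_H$, $H\in\fa_Q$. We say that $\phi$ \emph{has boundary values} if $\phi$ and $d\phi$ are horizontal.
\end{Def}

The operators $d$ and $\delta$ commute with taking components, so they preserve tameness. By (\ref{Cartan}), a horizontal $\phi$ has boundary values if and only if its critical components are killed by all $\partial_H-m_H$. By (\ref{dd}), the cochains with boundary values are stable under $d$ and $\delta$. They are also stable under $\fZ(\fg)$ and $G(\A_f)$. All three conditions need only be checked for maximal $Q$, since the dominant cone of any $\fa_Q$ is generated by the dominant rays of the maximal parabolics containing $Q$.

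Similarly, a $Q$-cochain $\psi$ is \emph{$Q$-tame} if $\ip{\re\nu-\mu}{H}\leq0$ whenever $R\subseteq Q$, $\psi_{R,\nu,\mu}\neq0$ and $H\in\fa_R^Q$ is $Q$-dominant. This property is preserved by $d^Q$, $\delta^Q$ and by $\partial_H,\iota_H$ for $H\in\fa_Q$. A critical component $\phi_{Q,\nu,\mu}$ of a tame cochain is $Q$-tame, because a $Q$-dominant vector becomes dominant after adding a suitable element of $\fa_Q$.

\begin{Def}\label{data}
For $\lambda\in\fa_P$, let $\cK_{P,\lambda}$ be the space of square-integrable null $P$-cochains of type $(\lambda,\lambda)$. The space of \emph{harmonic data} $\cH_{P,\lambda}=\bigoplus_i\cH^i_{P,\lambda}$ is the subspace of $\cK_{P,\lambda}$ killed by $\iota_H$ and $\partial_H-\ip{\lambda}{H}$ for all $H\in\fa_P$.
\end{Def}

By Corollary \ref{pos}, $d^P$ and $\delta^P$ vanish on $\cK_{P,\lambda}$. Only finitely many $\lambda$ occur, since $\lambda$ must be a weight of $\V$. By an \emph{eigenform} we mean a simultaneous eigenvector for $\fZ(\fg)$ and the Bernstein centers of all $G(\Q_p)$. It is in particular an eigenvector for the unramified Hecke operators.

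\begin{Lem}\label{Poincare}
The complex $C(\cA^2_{P,\nu})$ is acyclic unless $\nu$ is real, and in that case the inclusion of $\cH_{P,\nu}$, with zero differential, is a quasi-isomorphism. The $G(\A_f)$-module $\cH_{P,\lambda}$ is admissible and spanned by eigenforms with infinitesimal character $\chi_V$.
\end{Lem}

\begin{proof}
We may pass to null cochains. By (\ref{Cartan}) the summand of weight $\mu$ is acyclic if $\mu\neq\nu$. If $\mu=\nu$, then by (\ref{dd}) it is the tensor product of $\cH_{P,\nu}$ with the polynomial de Rham complex of $\fa_P$. This proves the first assertion. It follows that $\fZ(\fg)$ acts on $\cH_{P,\lambda}$ through $\chi_V$, and admissibility is Harish-Chandra's finiteness theorem. Finally, the conditions defining $\cH_{P,\lambda}$ inside the discrete spectrum are archimedean. So $\cH_{P,\lambda}$ is a direct sum of representations parabolically induced from irreducible representations of $L_P(\A_f)$, and the Bernstein centers act on each of these by scalars.
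\end{proof}

\section{A maximum principle}\label{s2}

The aim of this section is Proposition \ref{key}, which says that nonzero square-integrable harmonic forms are not coexact among tame forms.

\subsection{Dominant components}

A \emph{family} of $Q$-cochains is a set $\Phi$ of null $Q$-cochains having only finitely many exponents altogether. Operators and components are applied to a family member by member. A family is nonzero if some member is, and it is square-integrable, tame or horizontal if all members are.

The \emph{height} of $\nu$ is $\rho(\re\nu)$. Every $\alpha\in\Delta_R$ has positive height. Let $R_\alpha\supseteq R$ be the parabolic with $\fa_{R_\alpha}=\fa_R\cap\alpha^\perp$. Then for $\nu\in\fa_{R,\C}$,
\begin{equation}\label{height}
\ip{\re\nu}{\alpha}<0\ \Longrightarrow\ \nu_{R_\alpha}\text{ has greater height than }\nu.
\end{equation}
The first lemma is a variant of the familiar extraction of leading exponents, as in \cite[\S6]{Franke} and \cite[\S6]{BL}.

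\begin{Lem}\label{leading}
A nonzero family $\Psi$ of $Q$-cochains has a nonzero square-integrable component $\Psi_{R,\nu,\mu}$ with $R\subseteq Q$ and $\nu$ $Q$-dominant.
\end{Lem}

\begin{proof}
Among the nonzero components choose those with $\nu$ of maximal height, and among them one with $R$ minimal. By (\ref{height}), $\nu$ is $Q$-dominant. If the component were not square-integrable, Langlands' criterion would give a nonzero component along a smaller parabolic with exponent $\nu+c\alpha$, $\re c\geq0$. This contradicts the choice.
\end{proof}

\begin{Lem}[Maximum principle]\label{max}
A family $\Phi$ of cochains which is not tame has a nonzero square-integrable component $\Phi_{Q,\nu,\mu}$ with $\nu$ dominant and $\re\nu\neq\mu$.
\end{Lem}

\begin{proof}
Call $(Q,\nu,\mu)$ bad if $\Phi_{Q,\nu,\mu}\neq0$ and $\ip{\re\nu-\mu}{H}>0$ for some dominant $H\in\fa_Q$. Choose a bad triple with $\nu$ of maximal height and, subject to this, with $Q$ minimal. The nonzero components of the constant terms of $\Phi_{Q,\nu,\mu}$ are bad too, with the same $H$. So $\Phi_{Q,\nu,\mu}$ is square-integrable, as in the previous proof, and (\ref{ineq}) holds.

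Suppose $\nu$ is not dominant. Let $t\geq0$ be maximal such that $H'=H+t\re\nu$ is dominant. Then there is an $\alpha\in\Delta_Q$ with $\ip{H'}{\alpha}=0$ and $\ip{\re\nu}{\alpha}<0$. By (\ref{ineq}),
\[\ip{\re\nu-\mu}{H'}\geq\ip{\re\nu-\mu}{H}>0.\]
Since $H'\in\fa_{Q_\alpha}$, the triple $(Q_\alpha,\nu_{Q_\alpha},\mu_{Q_\alpha})$ is bad. By (\ref{height}) this contradicts the maximality of the height.
\end{proof}

\subsection{Eisenstein series}

For $F\in\cA_P$ and $s\in\fa_{P,\C}$ put $F_s=Fe^{\ip{s}{\log_P}}$. For $Q\supseteq P$ let
\[E^Q(F_s)(g)=\sum_{\gamma\in P(\Q)\backslash Q(\Q)}F_s(\gamma g),\qquad E=E^G,\]
and let $M(w)$ be the standard intertwining integrals. They continue meromorphically in $s$, with singularities along affine hyperplanes, and satisfy the usual functional equations \cite{Langlands}, \cite{BL}. The constant terms are \cite[\S6]{BL}
\begin{equation}\label{ct}
E(F_s)_Q=\sum_wE^Q\big(M(w)(F_{P_w})_s\big).
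\end{equation}
Here $w$ runs through the elements of $W$ with $w\Delta_0^P>0$ and $w^{-1}\Delta_0^Q>0$, and $P_w\subseteq P$ is the parabolic with Levi subgroup $L_P\cap w^{-1}L_Qw$. The exponents along $Q$ of the term indexed by $w$ are among the $(w(\nu'+s))_Q$, with $\nu'$ an exponent of $F$ along $P_w$.

Suppose that $F\in\cA^2_{P,\nu_1}$ and that $\lambda=\re\nu_1$ is dominant. Then $s=0$ lies on the unitary axis for the Levi subgroup of $P_\lambda$. Hence $E^{P_\lambda}(F_s)$ and the $M(w)F_s$ with $w\in W_\lambda(P,Q)$ are holomorphic at $s=0$, and the latter are square-integrable (\cite{Langlands}, \cite[Chapter VI]{MW}). We denote their values by $E^{P_\lambda}(F)$ and $M(w)F$.

Choose linear coordinates $s_1,\dots,s_k$ on $\fa_P$, and embed the field of meromorphic germs at $0$ into $\C((s_1))\cdots((s_k))$. A meromorphic germ $f(s)$ with values in functions on $G(\A)$ then has an expansion in monomials, whose coefficients we call the \emph{coefficients} of $f$. Each is a finite linear combination of Taylor coefficients of a holomorphic multiple of $f$. Since divisibility of holomorphic germs can be tested on formal power series, $f$ is holomorphic at $0$ if and only if no monomial involving a negative power occurs.

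The coefficients of $E(F_s)$ are automorphic forms. Their generalized infinitesimal characters are among those of $F$, and their exponents are limits, as $s\to0$, of exponents of $E(F_s)$. We write $E(F_s)_{Q,\nu}$ for the sum of the parts of $E(F_s)_Q$ whose exponent \emph{tends to} $\nu$. With this convention, taking components commutes with taking coefficients.

\begin{Lem}\label{terms}
Let $F\in\cA^2_{P,\nu_1}$ with $\lambda=\re\nu_1$ dominant. Suppose the term of (\ref{ct}) indexed by $w$ contributes to $E(F_s)_{Q,\nu}$, with $\nu$ dominant. Then $|\re\nu|\leq|\lambda|$. If $|\re\nu|=|\lambda|$, or if $w\fa_P\subseteq\fa_Q$, then $P_w=P$ and $\re\nu=w\lambda=\lambda$.
\end{Lem}

\begin{proof}
We have $\re\nu=(w(\lambda+\eta))_Q$, where $\eta$ is a combination of $\Delta_{P_w}^P$ with strictly negative coefficients. If $H\in\fa_Q$ is dominant, then $w^{-1}H$ lies in $\fa_{P_w}$ and is $P$-dominant, so
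\begin{equation}\label{eta}
\ip{\eta}{w^{-1}H}\leq0.
\end{equation}
The inequality is strict if $P_w\neq P$ and $H$ is in the open chamber of $\fa_Q$. Taking $H=\re\nu$ gives $|\re\nu|^2\leq\ip{w\lambda}{\re\nu}$, hence $|\re\nu|\leq|\lambda|$. In case of equality we get $\re\nu=w\lambda$. Then $(w\eta)_Q=0$, and the strict form of (\ref{eta}) forces $P_w=P$.

If $w\fa_P\subseteq\fa_Q$, then $w\fa_{P_w}=\fa_Q$, so $\re\nu=w(\lambda+\eta)$. Now (\ref{eta}) with $H=\re\nu$ reads $|\eta|^2\leq0$, and again $P_w=P$ and $\re\nu=w\lambda$. In both cases $w\lambda$ is dominant and therefore equal to $\lambda$.
\end{proof}

\begin{Prop}\label{tame}
Let $\lambda$ be dominant, $\kappa\in\cK_{P,\lambda}$ and $\phi(s)=E(\kappa_s)$.

$(i)$ For $w\in W_\lambda(P,Q)$, the cochain $M(w)\kappa_s$ has weight $\lambda$ and is killed by $d^Q$ and $\delta^Q$.

$(ii)$ Let $\nu$ be dominant. Write $\phi(s)_{Q,\nu,\mu}=a(s)+b(s)$, where
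\[a(s)=\sum_{w\in W_\lambda(P,Q)}M(w)\kappa_s\ \text{ if }\nu=\mu=\lambda,\qquad a(s)=0\ \text{ otherwise}.\]
Then $b(s)$ is killed by a finite product $\prod_i(\Box^Q-c_i(s))$, in which the $c_i$ are nonconstant polynomials.

$(iii)$ If $b(s)$ has square-integrable coefficients, then it is zero. The same holds for $\iota_Hb(s)$, $H\in\fa_Q$.

$(iv)$ The coefficients of $\phi(s)$ form a tame family.
\end{Prop}

\begin{proof}
By (\ref{box}), $\kappa_s$ is killed by a power of $\Box-c(s)$, where $c(s)=|\lambda|^2-\ip{\lambda+s}{\lambda+s}$. Since $\Box$ comes from $\fZ(\fg)$, so is every term of (\ref{ct}). Hence the part of the term indexed by $w$ which has exponent $\nu+(ws)_Q$ and weight $\mu$ is killed by a power of $\Box^Q-c_w(s)$, where
\[c_w(s)=c(s)+\ip{\nu+(ws)_Q}{\nu+(ws)_Q}-|\mu|^2.\]

Let $w\in W_\lambda(P,Q)$. Then $\nu=\lambda$ and $c_w=|\lambda|^2-|\mu|^2$, and Corollary \ref{pos} gives $|\mu|\leq|\lambda|$. As $w$ lies in the Levi subgroup of $P_\lambda$, the operator $M(w)$ commutes with $m_\lambda$ by \S\ref{cochains}. Thus $\ip{\mu}{\lambda}=|\lambda|^2$, so $\mu=\lambda$ and $c_w=0$. This proves $(i)$. By Lemma \ref{terms}, every other $w$ contributing to a dominant $\nu$ satisfies $w\fa_P\not\subseteq\fa_Q$. The quadratic part of $c_w$ is then nonzero, which proves $(ii)$.

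If the coefficients of $b(s)$ are square-integrable, then so is $b(s)$ for all small $s$ outside its polar set, because the inequalities in Langlands' criterion are strict. For a dense set of such $s$ no $c_i(s)$ is real, so $b(s)=0$ by Corollary \ref{pos}. The same argument applies to $\iota_Hb(s)$, since $\iota_H$ commutes with $\Box^Q$.

The coefficients of $\phi(s)$ are null and have finitely many exponents. If they were not all tame, Lemma \ref{max} would give a nonzero $\phi(s)_{Q,\nu,\mu}$ with square-integrable coefficients, $\nu$ dominant and $\nu\neq\mu$. It equals $b(s)$, contrary to $(iii)$.
\end{proof}

\subsection{Franke's filtration}

For $r\geq0$ let $\cA^{\leq r}$, resp.\ $\cA^{<r}$, be the space of automorphic forms all of whose dominant exponents satisfy $|\re\nu|\leq r$, resp.\ $|\re\nu|<r$. On each generalized eigenspace of $\fZ(\fg)$ this filtration has finitely many jumps. For $f\in\cA^{\leq r}$ and dominant $\lambda$ with $|\lambda|=r$, put
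\[\ell_\lambda f=\sum_{\re\nu=\lambda}f_{P_\lambda,\nu}.\]
Then $f\in\cA^{<r}$ if and only if all $\ell_\lambda f$ vanish, since $\lambda\in\fa_Q$ implies $Q\subseteq P_\lambda$.

For $F\in\cA^2_{P,\nu}$ with $\lambda=\re\nu$ dominant of length $r$, let $\mathrm{Eis}(F)$ be the coefficient of the monomial $1$ in $E(F_s)$. By Lemma \ref{terms} it lies in $\cA^{\leq r}$, and
\begin{equation}\label{lead}
\ell_\lambda\mathrm{Eis}(F)=E^{P_\lambda}(F),\qquad\ell_{\lambda'}\mathrm{Eis}(F)=0\quad(\lambda'\neq\lambda,\ |\lambda'|=r).
\end{equation}
Indeed, for $Q=P_\lambda$ the only $w$ in (\ref{ct}) that fixes $\lambda$ is $w=1$. So modulo $\cA^{<r}$ the map $\mathrm{Eis}$ is equivariant and does not depend on how the constant coefficient is extracted. We can now quote the description of the graded pieces.

\begin{Thm}[{\cite[Theorem 14]{Franke}}]\label{Franke}
Let $G$ be any connected reductive group over $\Q$. The map $\mathrm{Eis}$ identifies $\cA^{\leq r}/\cA^{<r}$ with the quotient of
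\[\bigoplus_P\ \bigoplus_{\nu\ \mathrm{dominant},\ |\re\nu|=r}\cA^2_{P,\nu}\]
by the relations $F\sim M(w)F$, for $F\in\cA^2_{P,\nu}$ and $w\in W_{\re\nu}(P,Q)$.
\end{Thm}

Franke's filtration depends on the choice of a function of the dominant vector $\re\nu$ which is strictly monotone for the dominance order. We have ordered these vectors by their length.

\begin{Prop}\label{key}
Let $\psi$ be a tame null cochain. If $\delta\psi$ is square-integrable, then $\delta\psi=0$.
\end{Prop}

\begin{proof}
We may work in one generalized eigenspace of $\fZ(\fg)$, and induct on the least $r\geq0$ with $\psi\in C(\cA^{\leq r})$. Put $\beta=\delta\psi$. By Corollary \ref{pos}, $d\beta=0$.

Suppose $r=0$. The real parts of the exponents of $\psi$ and of its derivatives are then combinations of simple roots with coefficients $\leq0$, while for $\beta$ the coefficients are $<0$. By the bound for an automorphic form on a Siegel set in terms of its exponents \cite[I.4.1]{MW}, all products of a derivative of $\psi$ with a derivative of $\beta$ are integrable. So we may integrate by parts, and $(\beta,\beta)=(\psi,d\beta)=0$.

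Suppose $r>0$, and let $\lambda$ be dominant of length $r$. By Theorem \ref{Franke} and (\ref{lead}),
\[\ell_\lambda\psi=\sum_iE^{P_\lambda}(\kappa_i)\]
for finitely many nonzero square-integrable null $P_i$-cochains $\kappa_i$, of types $(\nu_i,\mu_i)$ with $\re\nu_i=\lambda$. The operator $m_\lambda$ commutes with $E^{P_\lambda}$. Its eigenvalues on $\ell_\lambda\psi$ are $\geq|\lambda|^2$ because $\psi$ is tame, and its eigenvalue on $\kappa_i$ is $\leq|\lambda|^2$ by (\ref{ineq}). We may therefore discard the $\kappa_i$ for which the last inequality is strict. By Corollary \ref{pos}, the others lie in $\cK_{P_i,\lambda}$.

Since $\lambda\neq0$, the operator
\[T=-e_\lambda(\partial_\lambda+m_\lambda)^{-1}\]
is defined on cochains of type $(\lambda,\lambda)$. It preserves $\cK_{P_i,\lambda}$ and commutes with $E^{P_\lambda}$, and $\delta T+T\delta=1$ by (\ref{Cartan}). Let $\psi'$ be the sum of the $\mathrm{Eis}(T\kappa_i)$ over all $\lambda$ and $i$. By Proposition \ref{tame} it is tame and null, and $\ell_\lambda\psi'=T\ell_\lambda\psi$ by (\ref{lead}). As $\delta\ell_\lambda\psi=\ell_\lambda\beta=0$, we get $\ell_\lambda\delta\psi'=\ell_\lambda\psi$ for all $\lambda$. Thus $\psi-\delta\psi'$ is a tame null cochain in $C(\cA^{<r})$ whose image under $\delta$ is $\beta$, and the induction hypothesis applies.
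\end{proof}

We shall need this for Levi subgroups as well.

\begin{Prop}\label{keyQ}
Let $\nu\in\fa_Q$, and let $\psi$ be a null $Q$-cochain of type $(\nu,\nu)$.

$(i)$ If $\psi$ is square-integrable, then it is $Q$-tame.

$(ii)$ If $\psi$ is $Q$-tame and $\delta^Q\psi$ is square-integrable, then $\delta^Q\psi=0$.
\end{Prop}

\begin{proof}
Write $\psi=\sum p_i(\log_Q)e^{\ip{\nu}{\log_Q}}\psi_i$ with linearly independent polynomials $p_i$ and $\partial_H\psi_i=0$. The hypotheses of $(i)$ and $(ii)$ pass to the $\psi_i$, which by (\ref{box}) are killed by a power of $\Box^Q$. For $g\in G(\A_f)$, the function $l\mapsto e^{-\rho(\log_Ql)}\psi_i(lg)$ is a $K_Q$-equivariant automorphic form on $L_Q$, with values in the subspace $\V_\nu\subseteq\V$ of weight $\nu$.

On such forms $d^Q$ and $\delta^Q$ are formally adjoint invariant differential operators of square zero. By (\ref{box}), $\Box^Q$ is induced by an element of the center of the enveloping algebra of $L_Q$. For $R\subseteq Q$, subtracting (\ref{dd}) for $Q$ from (\ref{dd}) for $R$ shows that Proposition \ref{split} holds with $d,\delta,\Box,\fa_R$ replaced by $d^Q,\delta^Q,\Box^Q,\fa_R^Q$. Together with Lemma \ref{m} $(ii)$, $(iii)$, these are the only properties of $(G,K,\V,d,\delta)$ used in Corollary \ref{pos} and in this section; the results quoted on automorphic forms hold for all reductive groups. Hence Lemma \ref{max} and Proposition \ref{key} hold for $(L_Q,K_Q,\V_\nu,d^Q,\delta^Q)$. The latter gives $(ii)$. The former gives $(i)$, because a square-integrable form has no dominant exponent along a proper parabolic subgroup.
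\end{proof}

\section{Hecke summation}\label{s3}

We now show that the Eisenstein series of harmonic data with dominant exponent can be evaluated at $s=0$. We first prove that their coefficients are horizontal, which will make the critical components coclosed along the boundary.

\subsection{Horizontality}

\begin{Lem}\label{hor}
Let $\Phi$ be a tame family of cochains with $\delta\Phi=0$ which is not horizontal. Then there are a parabolic $Q$, a dominant $\nu\in\fa_Q$ and an $H\in\fa_Q$ such that $\iota_H\Phi_{Q,\nu,\nu}$ is nonzero and square-integrable.
\end{Lem}

\begin{proof}
Among the critical components with $\iota_H\Phi_{Q,\nu,\mu}\neq0$ for some $H\in\fa_Q$, choose one with $\nu$ of maximal height. Lemma \ref{leading}, applied to $\iota_H\Phi_{Q,\nu,\mu}$, gives a nonzero square-integrable $\iota_H\Phi_{R,\nu',\mu'}$ with $\nu'_Q=\nu$, $\mu'_Q=\mu$ and $\nu'$ $Q$-dominant. The vector $\re\nu'-\mu'$ lies in $\fa_R^Q$, so $Q$-tameness gives $\ip{\re\nu'-\mu'}{\re\nu'}\leq0$. By Corollary \ref{pos}, $\nu'=\mu'$. Since $\nu'$ is $Q$-dominant, its height is at least that of $\nu$. So we may assume from the start that $\nu=\mu$ and that $\iota_H\Phi_{Q,\nu,\nu}$ is nonzero and square-integrable.

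Suppose $\ip{\nu}{\alpha}<0$ for some $\alpha\in\Delta_Q$. By (\ref{height}) and maximality, the $\iota_{H'}$ with $H'\in\fa_{Q_\alpha}$ kill the component of $\Phi$ along $Q_\alpha$ of type $(\nu_{Q_\alpha},\nu_{Q_\alpha})$, and hence they kill $\Phi_{Q,\nu,\nu}$. We may therefore take $H=\alpha/|\alpha|$. For $\psi\in\Phi_{Q,\nu,\nu}$, the equation $\delta\psi=0$ becomes
\[\delta^Q\psi=(\partial_H+\ip{\nu}{H})\,\iota_H\psi\]
by (\ref{dd}). The right hand side is square-integrable and $\psi$ is $Q$-tame, so both sides vanish by Proposition \ref{keyQ}. But the only eigenvalue of $\partial_H+\ip{\nu}{H}$ here is $2\ip{\nu}{H}\neq0$. Hence $\iota_H\psi=0$ for all $\psi$, a contradiction. So $\nu$ is dominant.
\end{proof}

For $\omega\in\cH_{P,\lambda}$, formula (\ref{dd}) gives
\begin{equation}\label{domega}
d\omega_s=(e_s\omega)_s,\qquad\delta\omega_s=0.
\end{equation}

\begin{Lem}\label{M}
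Let $\lambda$ be dominant, $\omega\in\cH_{P,\lambda}$ and $w\in W_\lambda(P,Q)$. Then $M(w)\omega_s=\omega'(s)_{ws}$, where $\omega'(s)$ is holomorphic near $s=0$ and takes values in $\cH_{Q,\lambda}$.
\end{Lem}

\begin{proof}
The equation defines a holomorphic function $\omega'(s)$, killed by all $\partial_H-\ip{\lambda}{H}$. By Proposition \ref{tame} $(i)$ it takes values in $\cK_{Q,\lambda}$. It remains to see that it is killed by the $\iota_H$.

Factor $w$ into elementary symmetries of the Levi subgroup of $P_\lambda$ \cite[I.1.8]{MW}. The operator $M(w)$ factors accordingly, and harmonic data of a given level form a finite-dimensional space. So we may assume that $P$ and $Q$ are maximal in a parabolic $S\subseteq P_\lambda$ and that $w$ lies in $L_S$. Then $M(w)$ commutes with $\iota_H$ for $H\in\fa_S$, so these operators kill $\omega'(s)$. Moreover $M(w)$ commutes with $\delta$, so (\ref{domega}) and (\ref{dd}) give $\iota_{2\lambda+ws}\omega'(s)=0$. For $s\notin\fa_{S,\C}$, the vector $2\lambda+ws$ and $\fa_S$ span $\fa_{Q,\C}$. This proves the claim for such $s$, and for the remaining $s$ by continuity.
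\end{proof}

\subsection{Holomorphy}

\begin{Thm}\label{Hecke}
Let $\lambda\in\fa_P$ be dominant and $\omega\in\cH_{P,\lambda}$. Then $E(\omega_s)$ is holomorphic at $s=0$. Its value $E(\omega)$ has boundary values and is killed by $\delta$ and $\Box$. The map $\omega\mapsto E(\omega)$ commutes with $\fZ(\fg)$ and $G(\A_f)$, and $E(M(w)\omega)=E(\omega)$ for $w\in W_\lambda(P,Q)$.
\end{Thm}

\begin{proof}
Let $\Phi$ be the family of coefficients of $\phi(s)=E(\omega_s)$. It is tame by Proposition \ref{tame}, and $\delta\Phi=0$ by (\ref{domega}). For a parabolic $Q$ and a dominant $\nu\in\fa_Q$, write $\phi(s)_{Q,\nu,\nu}=a(s)+b(s)$ as in that proposition. By Lemma \ref{M}, $a(s)$ is holomorphic at $0$ and killed by $\delta^Q$ and the $\iota_H$, and $a(0)\in\cH_{Q,\nu}$.

\emph{Step 1: $\Phi$ is horizontal.} Otherwise Lemma \ref{hor} would give $Q,\nu,H$ such that $\iota_H\phi(s)_{Q,\nu,\nu}=\iota_Hb(s)$ is nonzero and has square-integrable coefficients. This contradicts Proposition \ref{tame} $(iii)$.

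\emph{Step 2: every coefficient of $b(s)$ is of the form $\delta^Q\psi$, with $\psi$ null, $Q$-tame and of type $(\nu,\nu)$.} By Step 1 and (\ref{dd}), $\delta^Q$ and $\delta$ agree on $\phi(s)_{Q,\nu,\nu}$. Hence $\delta^Qb(s)=0$. The polynomials $c_i$ of Proposition \ref{tame} are not identically zero, so we can write
\[\prod_i\big(1-x/c_i(s)\big)=1-xq_s(x),\]
where $q_s$ is a polynomial in $x$ whose coefficients are rational functions of $s$. Then
\[b(s)=\Box^Qq_s(\Box^Q)b(s)=\delta^Q\big(d^Qq_s(\Box^Q)b(s)\big).\]
The coefficients of $\phi(s)_{Q,\nu,\nu}$ are $Q$-tame, being critical components of tame cochains. So are those of $a(s)$, by Proposition \ref{keyQ} $(i)$, and hence those of $b(s)$. Each coefficient of $d^Qq_s(\Box^Q)b(s)$ is a finite linear combination of cochains $d^Q(\Box^Q)^k\beta$ with $\beta$ a coefficient of $b(s)$, so it is null and $Q$-tame.

\emph{Step 3: $\phi(s)$ is holomorphic at $0$.} Suppose that some monomial involving a negative power has a nonzero coefficient $\beta$. By Lemma \ref{leading}, $\beta$ has a nonzero square-integrable component $\beta_{Q,\nu,\mu}$ with $\nu$ dominant; the case $Q=G$ is allowed. Tameness gives $\ip{\re\nu-\mu}{\re\nu}\leq0$, so $\nu=\mu$ by Corollary \ref{pos}. As $a(s)$ is holomorphic, $\beta_{Q,\nu,\nu}$ is a coefficient of $b(s)$. By Step 2 and Proposition \ref{keyQ} $(ii)$ it vanishes, a contradiction.

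\emph{Step 4: $\phi=\phi(0)$ has boundary values.} We know that $\phi$ is horizontal and $\delta\phi=0$. Also $\Box\phi=0$, since $\Box\omega_s=(|\lambda|^2-\ip{\lambda+s}{\lambda+s})\omega_s$. Hence $d\phi$ is tame and $\delta d\phi=0$. If $d\phi$ were not horizontal, Lemma \ref{hor} would give $Q,\nu,H$, with $\nu$ dominant, such that $\iota_H(d\phi)_{Q,\nu,\nu}$ is nonzero and square-integrable. Write $b(0)=\delta^Q\psi$ as in Step 2. By (\ref{Cartan}),
\[\iota_H(d\phi)_{Q,\nu,\nu}=(\partial_H-m_H)(a(0)+b(0))=\delta^Q\big((\partial_H-m_H)\psi\big),\]
and this contradicts Proposition \ref{keyQ} $(ii)$.

\emph{Step 5: equivariance.} For $g\in G(\A_f)$, the function $x\mapsto\log_P(xg)-\log_P(x)$ is left $P(\A)$-invariant and depends only on the finite part of $x$. So $g\cdot\omega_s=\omega'(s)_s$ for a holomorphic function $\omega'(s)$, with values in a finite-dimensional subspace of $\cH_{P,\lambda}$ and with $\omega'(0)=g\cdot\omega$. Applying Step 3 to a basis of this subspace gives $g\cdot E(\omega)=E(g\cdot\omega)$. The same argument applies to elements of $\fZ(\fg)$. With Lemma \ref{M} it also applies to the functional equation $E(M(w)\omega_s)=E(\omega_s)$.
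\end{proof}

\section{Coherent cohomology and eigenforms}\label{s4}

It remains to show that the forms $E(\omega)$ span a subcomplex with the right cohomology, and then to remove the assumption that $V$ is irreducible.

\subsection{Irreducible coefficients}

Let $\cE$ be the complex of null cochains with boundary values, and $\cE^{\leq r},\cE^{<r}$ its intersections with $C(\cA^{\leq r}),C(\cA^{<r})$. Let $\overline\cH_r$ be the quotient of $\bigoplus\cH_{P,\lambda}$, summed over all $P$ and all dominant $\lambda$ of length $r$, by the relations $\omega\sim M(w)\omega$ for $w\in W_\lambda(P,Q)$. These relations make sense by Lemma \ref{M}.

\begin{Prop}\label{irr}
The map $E:\bigoplus_r\overline\cH_r\to\cE$ is an isomorphism of graded $G(\A_f)$-modules, $d\cE^{\leq r}\subseteq\cE^{<r}$, and the inclusion $\cE\subseteq C(\cA)$ is a quasi-isomorphism.
\end{Prop}

\begin{proof}
By Theorem \ref{Hecke}, $E$ is well defined and maps $\overline\cH_r$ into $\cE^{\leq r}$. The quotient in Theorem \ref{Franke} is the space of coinvariants of a finite groupoid, and forming it is exact. So Lemma \ref{Poincare} shows that the composite
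\[\overline\cH_r\longrightarrow\cE^{\leq r}/\cE^{<r}\hookrightarrow C(\cA^{\leq r}/\cA^{<r})\]
is an injective quasi-isomorphism, where $\overline\cH_r$ has zero differential. The filtration is finite on each generalized eigenspace of $\fZ(\fg)$. Hence all assertions follow once we know that the first arrow is surjective.

Let $\phi\in\cE^{\leq r}$. By Theorem \ref{Franke}, $\phi\equiv\sum\mathrm{Eis}(F^{P,\nu})$ modulo $C(\cA^{<r})$ for finitely many null $F^{P,\nu}\in C(\cA^2_{P,\nu})$, with $\nu$ dominant and $|\re\nu|=r$. After averaging we may assume that $M(w)F^{P,\nu}=F^{Q,w\nu}$ for all $w\in W_{\re\nu}(P,Q)$. We induct on the number of nonzero $F^{P,\nu}$.

Choose $F^{Q,\nu}\neq0$ with $\dim\fa_Q$ maximal, and put $\lambda=\re\nu$. We compute $\phi_{Q,\nu}$ from (\ref{ct}). By Lemma \ref{terms}, a term coming from some $F^{P,\nu_1}\neq0$ contributes only if $\re\nu_1=\lambda$, $w\lambda=\lambda$ and $P_w=P$. The last condition means $w\fa_P\supseteq\fa_Q$, so $w\in W_\lambda(P,Q)$ by maximality, and the contribution is $M(w)F^{P,\nu_1}=F^{Q,\nu}$. Thus $\phi_{Q,\nu}$ is a positive multiple of $F^{Q,\nu}$. In particular it is square-integrable. By tameness and Corollary \ref{pos}, it has type $(\lambda,\lambda)$. Since $\phi$ has boundary values, we conclude that $F^{Q,\nu}\in\cH_{Q,\lambda}$.

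By Lemma \ref{M}, all the $F^{P,\lambda}$ with $W_\lambda(Q,P)\neq\emptyset$ are harmonic data. Their Eisenstein series lie in $\cE^{\leq r}$, and subtracting them from $\phi$ lowers the number of nonzero terms.
\end{proof}

\subsection{Arbitrary coefficients}\label{general}

Now let $V$ be any finite-dimensional algebraic representation of $P_h$. Let $V^{\mathrm{ss}}$ be the same space, with the same action of the centralizer of $h$ and the trivial action of $\fp_-$. It is a direct sum of irreducible representations, so the previous constructions apply to it. The complexes for $V$ and $V^{\mathrm{ss}}$ have the same terms, and their differentials are related by
\[d_V=d_{V^{\mathrm{ss}}}+\theta,\qquad\theta=\sum_Ye(Y)\otimes Y\in\mathrm{End}_K(\V),\]
where $Y$ runs through an orthonormal basis of $\fp_-$, acting on $V$. We define weights, and cochains with boundary values, by means of $V^{\mathrm{ss}}$.

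\begin{Lem}\label{theta}
If $\phi$ has boundary values, then so does $\theta\phi$.
\end{Lem}

\begin{proof}
In the notation of \S\ref{weights}, write $\widetilde H_k=h_k+y_k$ with $h_k\in\fk$ and $y_k\in\fp_-$. Both lie in the $k$-th copy of $\mathfrak{sl}_2(\C)$, and for a suitable sign they are
\[h_k=\pm i\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad y_k=\begin{pmatrix}1&\pm i\\\pm i&-1\end{pmatrix}.\]
So $[h_k,y_k]=-2y_k$, and $[h_l,y_k]=0$ for $l\neq k$. As $\fp_-$ is abelian, it is killed by $\mathrm{ad}\,y_k$, and so it is spanned by lowest weight vectors for this $\mathfrak{sl}_2$. Hence the eigenvalues of $\mathrm{ad}\,h_k$ on $\fp_-$ are $\leq0$.

Let $Q$ be maximal and $H=\sum x_kH_k$ the dominant unit vector of $\fa_Q$, so that all $x_k\geq0$. On the factor $V^{\mathrm{ss}}$ of $\V$, the operator $m_H$ acts through $-\sum x_kh_k$, up to a constant. By the above, the action of $\fp_-$ on $V$ never lowers the eigenvalue of $m_H$, and the action of $\sum x_ky_k$ strictly raises it. By Lemma \ref{m} $(i)$, exterior multiplication never lowers it either. Compute $\theta$ in a basis containing $\sum x_ky_k$, which is the vector corresponding to $\widetilde H$. We find
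\[\theta=\theta_0+\theta_+,\]
where $\theta_+$ strictly raises the eigenvalues of $m_H$, while $\theta_0$ commutes with $m_H$ and anticommutes with $\iota_H$. Both commute with $K_Q$ and $\partial_H$. It follows that $\theta\phi$ satisfies the tameness condition along $Q$, and that its critical components along $Q$ are the images under $\theta_0$ of those of $\phi$. These images are killed by $\iota_H$ and $\partial_H-m_H$.
\end{proof}

\begin{Def}\label{EV}
Let $\Xi$ be the set of characters $\chi_{V'}$, for $V'$ an irreducible constituent of $V$. We define $\cE^*(V)\subseteq C^*_{(\fp,K)}(\cA\otimes V)$ as the span of the eigenforms which have boundary values and whose infinitesimal character lies in $\Xi$.
\end{Def}

Since $\theta$ commutes with $\fZ(\fg)$ and $G(\A_f)$, Lemma \ref{theta} shows that $\cE^*(V)$ is a subcomplex.

\begin{Thm}\label{main}
For every finite-dimensional algebraic representation $V$ of $P_h$, the complex $\cE^*(V)$ consists of admissible $G(\A_f)$-modules spanned by eigenforms, and its inclusion into $C^*_{(\fp,K)}(\cA\otimes V)$ is a quasi-isomorphism. Consequently there are Hecke-equivariant isomorphisms
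\[H^i(\Sh,\Vcan)\cong H^i(\cE^*(V)^\K),\]
compatible with change of level. If $V$ is irreducible, then $\cE^*(V)$ is the space of all cochains that have boundary values and are killed by $\Box$. It is killed by $\delta$, it is described by (\ref{model}), and its differential strictly decreases $|\lambda|$.
\end{Thm}

\begin{proof}
Admissibility follows from Harish-Chandra's finiteness theorem, since $\Xi$ is finite. Suppose $V$ is irreducible. By Lemma \ref{Poincare}, Theorem \ref{Hecke} and Proposition \ref{irr}, $\cE$ is spanned by eigenforms with infinitesimal character $\chi_V$. Conversely, such eigenforms are killed by $\Box$. So $\cE^*(V)=\cE$, and the assertions about irreducible $V$ follow from Theorem \ref{Hecke} and Proposition \ref{irr}.

In general, for a subquotient $V'$ of $V$, define $\cE_\Xi(V')$ as in Definition \ref{EV} but with the set $\Xi$ attached to $V$. As a graded space it depends only on $V'^{\mathrm{ss}}$, and additively so. Hence it is exact in $V'$. By the five lemma it suffices to show that $\cE_\Xi(V')\subseteq C^*_{(\fp,K)}(\cA\otimes V')$ is a quasi-isomorphism for irreducible $V'$. In that case $\cE_\Xi(V')$ is stable under $\delta$. It is the direct sum of its null part, which is the complex $\cE$ for $V'$, and a subcomplex on which $\Box$ is invertible, which is contracted by $\delta\Box^{-1}$. Now apply Proposition \ref{irr}.

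Finally, taking $\K$-invariants is exact, and (\ref{Su}) gives the isomorphisms with coherent cohomology.
\end{proof}

The cocycles of $\cE^*(V)$ are sums of closed eigenforms. So every eigenclass, for the Bernstein centers or just for the unramified Hecke operators, lifts to a cocycle with the same eigenvalues. This completes the proof of the theorem stated in the introduction.

\begin{Rmk}
Let $n=\dim X$. By Serre duality \cite{Harris90}, the cohomology of the subcanonical extension of $\widetilde V$ in degree $i$ is dual to $H^{n-i}$ of the finite-dimensional complex $\cE^*(V^*\otimes\bigwedge^n(\fg/\fp)^*)^\K$.
\end{Rmk}

\begin{Rmk}
Theorem \ref{Hecke} fails without the dominance of $\lambda$. On a modular curve in weight $0$, the function $1$ at a cusp is a harmonic datum with $\lambda=-\rho$. Its Eisenstein series for the cusp $\infty$ of $\Gamma_0(6)$ is
\[\frac{E(6z,s)-2^{-s}E(3z,s)-3^{-s}E(2z,s)+6^{-s}E(z,s)}{6^s(1-2^{-2s})(1-3^{-2s})},\]
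where $E(z,s)=1+s\log(y|\eta(z)|^4)+O(s^2)$ is the series of level one and $\eta$ is Dedekind's function. This has a pole at $s=0$, with residue a nonzero multiple of $\log|\eta(z)\eta(6z)\eta(2z)^{-1}\eta(3z)^{-1}|$.
\end{Rmk}

\begin{Rmk}
For irreducible $V$ and $\omega\in\cH_{P,\lambda}$, (\ref{domega}) expresses the differential as a residue:
\[dE(\omega)=\operatorname*{Res}_{t=0}E\big((e_H\omega)_{tH}\big)\qquad\text{for generic }H\in\fa_P.\]
Hecke's series of weight $2$ shows that it can be nonzero, so the left hand side of (\ref{model}) is in general larger than the cohomology. It need not be square-integrable, even when $P$ is maximal. For example, the constant term of the Siegel Eisenstein series of genus $2$, weight $2$ and level one along the Klingen parabolic has a component of exponent $0$, which is Hecke's non-holomorphic series. Its differential therefore has the exponent $0$ as well. We do not evaluate these residues in general.
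\end{Rmk}

\end{document}
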